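# Unique continuation for the Pauli–Fierz Hamiltonian with critical potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a nonzero eigenstate of the $N$-electron Pauli–Fierz Hamiltonian is nonzero at almost every electron configuration. The scalar and pair potentials lie in $L^{3/2}+L^\infty$, the vector potential lies in $L^3+L^\infty$, and the cutoff needs no extra ultraviolet moment. Strong unique continuation holds wherever the vector potential satisfies a dyadic summability condition, and hence everywhere if it lies in $L^q_{\rm loc}$ for some $q>3$. The results are new without photons as well. They give the Hohenberg–Kohn theorem for interacting electrons in Lieb's class $L^{3/2}+L^\infty$.

## 1. Introduction

For one particle in $\mathbb R^3$, unique continuation is known at the scale-invariant exponents. Jerison and Kenig [11] treated scalar potentials in $L^{3/2}_{\rm loc}$, and Wolff [18, 19] treated gradient terms with coefficients in $L^3_{\rm loc}$. Koch and Tataru [13] also allowed terms in divergence form, under a dyadic summability condition. Applied in $\mathbb R^{3N}$, these theorems require exponents that grow with $N$.

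The many-body problem matters for density-functional theory. Lieb [14] set up that theory for potentials in $L^{3/2}+L^\infty$ and observed that the Hohenberg–Kohn argument needs ground states that are nonzero almost everywhere. Garrigue [5, 6] proved strong unique continuation for every $N$ when the scalar potentials, $\operatorname{div}\mathbf A$ and the magnetic field lie in $L^p_{\rm loc}$ with $p>2$, and $\mathbf A\in L^q_{\rm loc}$ with $q>6$. Following Simon [16, Section C.9], he conjectured in [6] that $p=3/2$ and $q=3$ suffice. Corso has reached a larger class of potentials for non-interacting systems; see the account in [1].

Csirik [1] extended Garrigue's theorem to electrons coupled to quantized photons. His Theorem 3.1 assumes $v,\operatorname{div}\mathbf A,\operatorname{curl}\mathbf A\in L^p_{\rm loc}$ with $p>2$, $\mathbf A\in L^6_{\rm loc}$, and the ultraviolet condition $\omega\widehat\chi\in L^2$. Its strong continuation statement excludes configurations in which two electrons collide.

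We prove nonvanishing almost everywhere without any of these assumptions. We also prove strong unique continuation, collisions included, for critical scalar potentials and a summability condition on $\mathbf A$. This settles the three-dimensional case of Garrigue's conjecture, except for strong continuation at the null set of points where that condition fails.

The proof has three ingredients.

1. **The heat operator.** Escauriaza [3] and Escauriaza and Vega [4] derived Carleman estimates for the heat operator from bounds for the Hermite operator, and [4] deduces elliptic estimates from them; see also [10]. The Gaussian weight factors over the particles. This lets us work in norms that are $L^6$ in one three-dimensional variable and $L^2$ in the others, as in many-body scattering theory [8, 9].
2. **Random exponential weights.** We handle $\mathbf A$ by Wolff's method [19] of adapting an exponential weight to the solution. We prove a version of his lemma that holds for most weights, so that one weight serves all particles.
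3. **Photon moments.** An exponential moment bound makes the quantized field a lower-order term. No derivative of the field is ever taken.

Section 3 states the results and Section 4 proves them, using a Carleman estimate established in Appendix A. Appendix B shows that the exponents for strong continuation cannot be lowered.

## 2. Setting

We use the model of [1], with a general pair interaction. Put $d=3N$ and $X=(x_1,\dots,x_N)\in\mathbb R^d$. Let $\mathcal F$ be the symmetric Fock space over $L^2(\mathbb R^3\times\{1,2\})$, and set
$$\omega(k)=|k|,\qquad H_{\rm rad}=\mathrm d\Gamma(\omega),\qquad \mathcal K_N=(\mathbb C^2)^{\otimes N}\otimes\mathcal F .$$
The cutoff satisfies
$$\widehat\chi(k)=\overline{\widehat\chi(-k)},\qquad \widehat\chi\in L^2,\qquad \widehat\chi/\sqrt\omega\in L^2. \tag{2.1}$$
The quantized vector potential is $\mathfrak A^\mu(x)=a^*(G^\mu_x)+a(G^\mu_x)$, where $G_x^\mu(k,\lambda)=2^{-1/2}\varepsilon^\mu_\lambda(k)\widehat\chi(-k)e^{-ik\cdot x}$ and the $\varepsilon_\lambda$ are real transverse polarization vectors. The potentials are real, $w$ is even, and
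$$v,w\in L^{3/2}(\mathbb R^3)+L^\infty(\mathbb R^3),\qquad \mathbf A\in L^3(\mathbb R^3,\mathbb R^3)+L^\infty(\mathbb R^3,\mathbb R^3). \tag{2.2}$$
For a coupling $e\ge0$, let $\pi_n=\sigma_n\cdot(-i\nabla_n-e\mathfrak A(x_n)+\mathbf A(x_n))$ and
$$H^{v,\mathbf A}=\frac12\sum_n\pi_n^2+H_{\rm rad}+\sum_n v(x_n)+\sum_{n<m}w(x_n-x_m).$$

The form $q$ of this operator is bounded on $\mathcal Q=H^1(\mathbb R^d,\mathcal K_N)\cap D(H_{\rm rad}^{1/2})$, and
$$q(\Phi,\Phi)+C\|\Phi\|^2\ge c\|\Phi\|_{\mathcal Q}^2 . \tag{2.3}$$
This is [1, Proposition 4.1] for the Coulomb interaction. It persists for general $w$, which is infinitesimally form bounded.

An eigenstate is an antisymmetric $\Psi\in\mathcal Q$ such that
$$q(\Phi,\Psi)=E\langle\Phi,\Psi\rangle \tag{2.4}$$
for all antisymmetric $\Phi\in\mathcal Q$. Since $q$ is invariant under permutations, (2.4) then holds for all $\Phi\in\mathcal Q$. All our statements and proofs also apply to the spinless operator, in which the contraction with $\sigma_n$ is omitted.

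Let $\langle\cdot,\cdot\rangle_x$ denote the inner product in all variables except $x_1=x$. The density and the combined current density are
$$\rho_\Psi=N\langle\Psi,\Psi\rangle_x,\qquad \mathbf j^{\rm c}_\Psi=N\operatorname{Re}\langle\Psi,(-i\nabla_1-e\mathfrak A(x))\Psi\rangle_x+\tfrac N2\operatorname{curl}\langle\Psi,\sigma_1\Psi\rangle_x .$$
The last term is absent without spin. We write $|\cdot|$ for fiber norms and $\|\cdot\|$ for the $L^2$ norm in $X$.

## 3. Main results

A function $\Psi$ *vanishes to infinite order* at $X_0$ if $\|\Psi\|_{L^2(B_r(X_0))}=O(r^m)$ as $r\downarrow0$, for every $m$.

**Theorem 3.1 (Unique continuation).** *Assume (2.1) and (2.2), and let $\Psi\neq0$ be an eigenstate of $H^{v,\mathbf A}$.*

*(i) $\Psi(X)\ne0$ for almost every $X$, and $\rho_\Psi>0$ almost everywhere.*

*(ii) $\Psi$ does not vanish to infinite order at any $X_0=(x^0_1,\dots,x^0_N)\in\mathbb R^{3N}$ such that*
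$$\sum_{j\ge0}\|\mathbf A\|_{L^3(2^{-j-1}\le|x-x_n^0|<2^{-j})}<\infty,\qquad n=1,\dots,N. \tag{3.1}$$

*(iii) There are no $X_0\in\mathbb R^{3N}$ and $\epsilon>0$ with $\|\Psi\|_{L^2(B_r(X_0))}=O(\exp(-r^{-\epsilon}))$ as $r\downarrow0$.*

Condition (3.1) is of the type used in [13]. It holds whenever each $x_n^0$ is a Lebesgue point of $|\mathbf A|^3$. By Hölder's inequality it holds at every point if $\mathbf A\in L^q_{\rm loc}$ for some $q>3$. Thus Theorem 3.1 contains [1, Theorem 3.1].

At $e=0$ the theorem applies to ordinary many-body Schrödinger and Pauli operators. Theorem 4.4 below also covers local solutions for the operators of [6], with $v$, $w$ and an independent Zeeman field in $L^{3/2}_{\rm loc}$.

**Theorem 3.2 (Hohenberg–Kohn).** *Assume (2.1), and fix $e\geq0$ and $w$. Let $\Psi_k$ be normalized ground states of $H^{v_k,\mathbf A_k}$, $k=1,2$, with energies $E_k$ and potentials as in (2.2). Suppose that they have the same density $\rho$.*

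*(i) If $\mathbf A_1=\mathbf A_2$, then $v_1-v_2=(E_1-E_2)/N$ almost everywhere.*

*(ii) Let $w(x)=1/|x|$, $e>0$ and $\widehat\chi\not\equiv0$. Suppose that $\mathbf j^{\rm c}_{\Psi_2}=\mathbf j^{\rm c}_{\Psi_1}+\rho\nabla\vartheta$ for a real $\vartheta\in W^{1,1}_{\rm loc}$ with $\nabla\vartheta\in L^3+L^\infty$. Suppose also that $\widehat\chi\ne0$ almost everywhere, or that $e^{\alpha|x|}\rho\in L^1$ for some $\alpha>0$. Then, almost everywhere,*
$$\mathbf A_2=\mathbf A_1-\nabla\vartheta,\qquad v_1-v_2=(E_1-E_2)/N .$$

Part (i) with $e=0$ and $\mathbf A_k=0$ is the Hohenberg–Kohn theorem in Lieb's class. Part (ii) is [1, Theorem 3.2] without its local regularity and ultraviolet hypotheses.

*Remark (What remains open).* We do not know whether (3.1) can be dropped from Theorem 3.1(ii). At points where it fails, we prove only (iii). We also have not removed the alternative on $\widehat\chi$ and $\rho$ in Theorem 3.2(ii), which is inherited from [1].

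## 4. Proofs

### 4.1. Preliminaries

Put $\omega_1=\min(\omega,1)$ and $M=\mathrm d\Gamma(\omega_1)\le H_{\rm rad}$. By (2.1), $\|G^\mu_x/\sqrt{\omega_1}\|_2$ is bounded uniformly in $x$. We use the standard estimate
$$|a(h)\phi|,\ |a^*(h)\phi|\le\|h/\sqrt{\omega_1}\|_2\,|(M+1)^{1/2}\phi| . \tag{4.1}$$
For earlier weighted estimates in the photon variables, see [7, 15].

**Lemma 4.1 (Photon moments).** *For every eigenstate $\Psi$ there is $\gamma_0>0$ with $e^{\gamma_0M}\Psi\in\mathcal Q$.*

*Proof.* Let $0<\gamma_0\le1$ and $F=\exp(\gamma_0\min(M,T))$ with $T>0$. Both $F$ and $F^{-1}$ preserve $\mathcal Q$.

In the momentum representation $M$ is a multiplication operator, and creating or annihilating a photon changes its value by at most one. Hence the kernel of $F^{\pm1}\mathfrak A^\mu F^{\mp1}-\mathfrak A^\mu$ is bounded in modulus by $C\gamma_0$ times the kernel of $a^*(|G^\mu_x|)+a(|G^\mu_x|)$. Applying (4.1) to the componentwise modulus of a vector, we get
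$$\|(F^{\pm1}\pi_nF^{\mp1}-\pi_n)\Phi\|\le C\gamma_0\|\Phi\|_{\mathcal Q},$$
uniformly in $T$. The other terms of $q$ commute with $F$. For $\Phi=F\Psi$, equations (2.4) and (2.3) therefore give
$$E\|\Phi\|^2=q(F\Phi,F^{-1}\Phi)\ge(c-C\gamma_0)\|\Phi\|_{\mathcal Q}^2-C\|\Phi\|^2 .$$
Fix $\gamma_0$ so small that $\|\Phi\|_{\mathcal Q}^2\le C\|\Phi\|^2$. For every $m>0$ we have $\|\Phi\|^2\le e^{2\gamma_0m}\|\Psi\|^2+m^{-1}\|\Phi\|^2_{\mathcal Q}$. A large $m$ bounds $\|\Phi\|_{\mathcal Q}$ independently of $T$. Let $T\to\infty$. ∎

We now pass to a differential inequality. Let $\mathcal I\subset\mathbb R^N$ consist of the unit vectors $e_n$ and $(e_n-e_m)/\sqrt2$, $n<m$. For $\nu\in\mathcal I$ put $x_\nu=\sum_n\nu_nx_n\in\mathbb R^3$.

Let $K\ge0$ be a self-adjoint operator on a separable Hilbert space $\mathcal K$, and let $P=-\Delta+K$. Given nonnegative functions $V_\nu\in L^{3/2}_{\rm loc}(\mathbb R^3)$ and $A_n\in L^3_{\rm loc}(\mathbb R^3)$ and a constant $b\ge0$, set
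$$V=\sum_\nu V_\nu(x_\nu),\qquad W=b+\sum_nA_n(x_n).$$
We consider $u\in H^1_{\rm loc}(\mathbb R^d,\mathcal K)$ with $K^{1/2}u\in L^2_{\rm loc}$ such that
$$\begin{gathered}Pu=f+\operatorname{div}g,\\ |f|\le(V+W^2)|u|+W|\nabla u|+f^\sharp,\qquad |g|\le W|u|+g^\sharp .\end{gathered} \tag{4.2}$$
Here $f^\sharp,g^\sharp\in L^2_{\rm loc}$ are nonnegative. The equation is tested against compactly supported functions of the same class as $u$.

Call $u$ *admissible* if there are $V_\nu$, $A_n$, $\gamma>0$ and $\Theta\in L^2_{\rm loc}$ such that (4.2) holds for all sufficiently large $b$ with
$$f^\sharp=g^\sharp=e^{-\gamma b^2}\Theta .$$

**Lemma 4.2 (Reduction).** *Every eigenstate is admissible, with $K=2H_{\rm rad}$ and $A_n=C|\mathbf A|$.*

*Proof.* Write $\pi_n=p_n+\mathcal B_n$ with $p_n=-i\sigma_n\cdot\nabla_n$. Then (2.4) says that $P\Psi=f+\operatorname{div}g$, where $\operatorname{div}g=-\sum_np_n\mathcal B_n\Psi$ and
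$$f=-\sum_n(\mathcal B_np_n+\mathcal B_n^2)\Psi+2\Big(E-\sum_nv(x_n)-\sum_{n<m}w(x_n-x_m)\Big)\Psi .$$
Let $\Lambda\ge1$, and let $\mathfrak A^{(j)}$ be a product of $j\in\{1,2\}$ field components. Each component raises $M$ by at most one, so (4.1) bounds $\mathfrak A^{(j)}$ by $C\Lambda^{j/2}$ on the subspace $M\le\Lambda$. Split a vector $\phi$ into its part with $M\le\Lambda$ and its parts with $\Lambda+i<M\le\Lambda+i+1$, $i\geq0$. This gives
$$|\mathfrak A^{(j)}\phi|\le C\Lambda^{j/2}|\phi|+Ce^{-\gamma_0\Lambda/2}|e^{\gamma_0M}\phi| .$$
Hence (4.2) holds with $b=C\sqrt\Lambda$ and remainders $e^{-\gamma_0\Lambda/2}\Theta$, where
$$\Theta=C|\nabla e^{\gamma_0M}\Psi|+C\Big(1+\sum_n|\mathbf A(x_n)|\Big)|e^{\gamma_0M}\Psi| .$$
This function lies in $L^2$ by Lemma 4.1 and the Sobolev inequality in each $x_n$. ∎

**Lemma 4.3 (Local energy estimate).** *There are $\eta_*>0$ and $C$, depending only on $N$, with the following property. Let $u$ satisfy (4.2), let $\varpi\ge0$ be Lipschitz with compact support, and let $\mu\ge b$ be a positive function. If the norms $\|V_\nu\|_{3/2}$ and $\|A_n\|_3$ over the corresponding projections of $\operatorname{supp}\varpi$ are at most $\eta_*$, then*
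$$\|\varpi\nabla u\|+\|\varpi Wu\|\le C\|(|\nabla\varpi|+\mu\varpi)u\|+C\|\varpi(f^\sharp/\mu+g^\sharp)\| .$$

*Proof.* Let $Y$ be the sum of the two norms on the right. Test the equation with $\varpi^2u$, drop the nonnegative term containing $K$, and use Young's inequality. This gives
$$\|\varpi\nabla u\|^2\le C\int(V+W^2)\varpi^2|u|^2+CY^2 .$$
By the Sobolev inequality in each $x_\nu$, the integral is at most $C\eta_*\|\varpi\nabla u\|^2+CY^2$. Both bounds follow for small $\eta_*$. ∎

### 4.2. Proof of Theorem 3.1

By Lemma 4.2, it suffices to prove the next theorem. Positivity of $\rho_\Psi$ then follows from Fubini's theorem.

**Theorem 4.4 (Continuation for the differential inequality).** *An admissible $u$ is zero in each of the following cases.*

*(a) It vanishes on a set of positive measure.*

*(b) It vanishes to infinite order at a point $X_0$, and (3.1) holds with $A_n$ in place of $\mathbf A$.*

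*(c) $\|u\|_{L^2(B_r(X_0))}=O(\exp(-r^{-\epsilon}))$ for some $X_0$ and $\epsilon>0$.*

The proof uses the following estimate, which is proved in Appendix A. Put $\mathcal T=\frac{d+1}2+\mathbb Z$.

**Proposition 4.5 (Carleman estimate on an annulus).** *There is $C_0=C_0(N)$ such that, for every $\ell>1$, there are $\eta_0>0$, $\tau_0$ and $C_1$, depending only on $N$ and $\ell$, with the following property. Let $\tau_0\le\tau\in\mathcal T$ and $0<\eta\le\eta_0$. Let $u$ satisfy (4.2), with $u,f^\sharp,g^\sharp$ supported in $\{1/\ell\le|X|\le\ell\}$ and*
$$\|V_\nu\|_{3/2}\le\eta_0,\qquad\|A_n\|_3\le\eta_0,\qquad\|A_n\|_{L^3(|x|\ge1/\tau)}\le\eta,\qquad b^2\le\eta\tau .$$
*Then*
$$\big\||X|^{-\tau}u\big\|\le e^{C_1\eta\tau}\Big(\frac{C_0}\tau\big\||X|^{2-\tau}f^\sharp\big\|+C_1\big\||X|^{1-\tau}g^\sharp\big\|\Big). \tag{4.3}$$

It is essential that $C_0$ does not depend on $\ell$.

*Proof of Theorem 4.4.* We begin with cases (b) and (c), and translate $X_0$ to the origin. Let $L\ge1$ be a constant depending only on $N$, to be fixed below. Take the constants of Proposition 4.5 for $\ell=e^{3L}$, and put
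$$R_j=e^{-jL},\qquad S_j=\{R_{j+1}\le|X|<R_j\}.$$

**Step 1: The weight.** Choose $j_0\ge3$ so large that $6Lj\le\gamma R_j^{-1}$ for $j\ge j_0$, and
$$R_{j_0-1}+\sum_n\|A_n\|_{L^3(B_{R_{j_0-3}})}+\sum_\nu\|V_\nu\|_{L^{3/2}(B_{R_{j_0-3}})}\le\min\Big(\eta_0,\eta_*,\frac1{2C_1}\Big).$$
This choice can be made locally uniformly in $X_0$.

Given a large $\tau\in\mathcal T$, let $\tau_j=\tau$ for $j\le j_0-1$. For $j\ge j_0-1$ define recursively
$$\eta_j=R_j+\sum_n\|A_n\|_{L^3(R_{j+1}/(2\tau_j)\le|x|\le R_{j-2})},\qquad\tau_{j+1}=\tau_j+\lfloor2C_1\eta_j\tau_j\rfloor .$$
Then $\tau_j\in\mathcal T$ and $\tau_j\le\tau_{j+1}\le2\tau_j$. Let $h$ be the continuous convex function with $h(0)=0$ and slope $\tau_j$ on $[jL,(j+1)L]$. We evaluate $h$ at $-\log|X|$ and put $m_j=\|e^hu\|_{L^2(S_j)}$.

**Step 2: An inequality for three shells.** Fix $j\ge j_0$. Put $\eta=\min(\eta_{j-1},\eta_j)$ and $b^2=6Lj\tau_j/\gamma$. Then $(R_jb)^2\le R_j\tau_j\le\eta\tau_j$.

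Let $\zeta$ be a radial cutoff that equals one on $S_{j-1}\cup S_j\cup S_{j+1}$ and vanishes outside $S_{j-2}\cup\dots\cup S_{j+2}$. We arrange that $\nabla\zeta$ is supported in the logarithmic middle thirds of $S_{j\pm2}$, and that $|X||\nabla\zeta|+|X|^2|\Delta\zeta|\le C/L$. By the product rule, $\zeta u$ satisfies (4.2) with $f^\sharp$ increased by
$$2|\nabla\zeta|(|\nabla u|+W|u|)+|\Delta\zeta||u|+|\nabla\zeta|g^\sharp .$$
We restrict the remainders to these five shells, and the potentials to $B_{R_{j-2}}$.

The substitution $X=R_jX'$ preserves the norms of $V_\nu$ and $A_n$ and the form of (4.3). It replaces $b$ by $R_jb$ and $K$ by $R_j^2K$. Thus (4.3) applies to $\zeta u$ with the parameters $\tau_j$ and $\eta$.

To estimate the new terms, use Lemma 4.3 with $\mu=\tau_j/|X|$, which exceeds $b$ on these shells for large $\tau$. Take for $\varpi$ the product of $|X|^{1-\tau_j}$ and a cutoff that equals one on the middle thirds and is supported in $S_{j\pm2}$. We obtain
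$$\big\||X|^{-\tau_j}u\big\|_{L^2(S_j)}\le e^{C_1\eta\tau_j}\Big(\frac{C_2}L\big\||X|^{-\tau_j}u\big\|_{L^2(S_{j-2}\cup S_{j+2})}+C'R_{j+3}^{-\tau_j}e^{-\gamma b^2}\Big).$$
Here $C_2\geq1$ depends only on $N$, and $C'$ is independent of $j$ and $\tau$. Since $C_1\eta\le1$, the choice of $b$ makes the last term contribute at most $C'e^{-j}$.

Let $h_j$ be the affine function that agrees with $h$ on $[jL,(j+1)L]$. Then $e^{h_j}=c_j|X|^{-\tau_j}$ with $c_j\le1$. Both $\tau_{j+1}-\tau_j$ and $\tau_j-\tau_{j-1}$ are at least $C_1\eta\tau_j-1$, so $h_j+C_1\eta\tau_j\le h+1$ on $S_{j\pm2}$. Multiply the last display by $c_j$ and fix $L=12C_2$. This yields
$$m_j\le\tfrac14(m_{j-2}+m_{j+2})+C'e^{-j},\qquad j\ge j_0. \tag{4.4}$$

**Step 3: The sum $\sum_jm_j$ is finite.** Fix $\tau$. Since $\eta_j\to0$, we have $\tau_j=e^{o(j)}$, and so $h\le e^{o(j)}$ on $S_j$. This settles case (c).

In case (b), the numbers $\epsilon_i=\sum_n\|A_n\|_{L^3(R_{i+1}\le|x|<R_i)}$ are summable. For $j<J$, the annulus defining $\eta_j$ is covered by the shells with $j-2\le i\le j+3\log\tau_J$. Hence, for $j_0\le j_1<J$,
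$$\log\tau_J\le\log\tau_{j_1}+2C_1\sum_{j_1\le j<J}\eta_j\le\log\tau_{j_1}+C+C\log\tau_J\sum_{i\ge j_1-2}\epsilon_i .$$
For large $j_1$ the last term can be absorbed, so the $\tau_J$ are bounded. Thus $e^h$ is bounded by a power of $1/|X|$, and vanishing to infinite order gives $\sum_jm_j<\infty$.

**Step 4: Conclusion in cases (b) and (c).** We may now sum (4.4) and absorb. Since $h(t)\ge\tau t$, with equality for $t\le j_0L$, we get
$$\big\||X|^{-\tau}u\big\|_{L^2(B_{R_{j_0}})}\le\sum_{j\ge j_0}m_j\le m_{j_0-2}+m_{j_0-1}+2C'\le CR_{j_0}^{-\tau},$$
with $C$ independent of $\tau$. Letting $\tau\to\infty$ shows that $u=0$ on $B_{R_{j_0}}$.

Condition (c) holds at every point near which $u$ vanishes, and the radius $R_{j_0}$ is locally uniform in the center. The open set of such points is therefore closed. Hence $u=0$.

**Step 5: Case (a).** We use the argument of de Figueiredo and Gossez [2]. Let $Z$ be the zero set of $u$. Choose a density point $X_0$ of $Z$ such that each $x_n^0$ is a Lebesgue point of $A_n^3$. Then (3.1) holds at $X_0$.

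Put $m(r)=\|u\|_{L^2(B_r(X_0))}+e^{-\gamma/r^2}$, and let $\varpi$ be a standard cutoff between $B_r(X_0)$ and $B_{2r}(X_0)$. Hölder's and Sobolev's inequalities in $\mathbb R^d$, and Lemma 4.3 with $b=\mu=1/r$, give
$$\|u\|_{L^2(B_r(X_0))}\le C|B_{2r}(X_0)\setminus Z|^{1/d}\,\|\nabla(\varpi u)\|=o(1)\,m(2r).$$
Thus $m(r)=o(m(2r))$. By iteration, $u$ vanishes to infinite order at $X_0$, and case (b) applies. ∎

### 4.3. Proof of Theorem 3.2

(i) This is the usual argument [14]. Put $I=\int(v_1-v_2)\rho$. The variational principle gives $E_1\le E_2+I$ and $E_2\le E_1-I$. Both must be equalities, so $\Psi_1$ is a ground state of both Hamiltonians. Subtracting the two equations (2.4) gives
$$\Big(\sum_n(v_1-v_2)(x_n)-E_1+E_2\Big)\Psi_1=0$$
as distributions. The left side is locally integrable, so it vanishes almost everywhere. By Theorem 3.1(i), so does the bracket. Averaging $x_2,\dots,x_N$ over a ball shows that $v_1-v_2$ is constant, and the constant is $(E_1-E_2)/N$.

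(ii) The state $e^{-i\sum_n\vartheta(x_n)}\Psi_2$ is a ground state for $(v_2,\mathbf A_2+\nabla\vartheta)$ with energy $E_2$. Its density and combined current density are those of $\Psi_1$. We may therefore assume $\vartheta=0$.

We now use [1, Proposition 4.4]. It assumes only (2.1), (2.2), $e>0$, $\widehat\chi\not\equiv0$ and the alternative stated in (ii). It asserts that two ground states with the same $\rho$ and $\mathbf j^{\rm c}$ satisfy $\rho(\mathbf A_1-\mathbf A_2)=0$. Theorem 3.1(i) gives $\mathbf A_1=\mathbf A_2$, and part (i) completes the proof. ∎

## Appendix A. Many-body Carleman estimates

For $\nu\in\mathcal I$, complete $x_\nu$ to orthogonal coordinates on $\mathbb R^d$ and put $L^p_\nu=L^p(\mathbb R^3_{x_\nu};L^2(\mathbb R^{d-3}))$. Let $\mathcal N=\frac12(-\Delta+|X|^2-d)$, and let $\Pi_m$ be its spectral projection for the eigenvalue $m\in\mathbb N_0$. For $N=1$ the following bounds are known; see [4, 10].

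**Lemma A.1 (Hermite estimates).** *For $\nu,\nu'\in\mathcal I$, $m\in\mathbb N_0$ and $\operatorname{Re}z\in\frac12+\mathbb Z$,*
$$\|\Pi_m\|_{L^2\to L^6_\nu}\le C,\qquad\|(\mathcal N-z)^{-1}\|_{L^{6/5}_{\nu'}\to L^6_\nu}\le C,$$
*where $C$ depends only on $N$.*

*Proof.* Suppose first that $\nu\cdot\nu'\ne0$, which includes $\nu=\nu'$. By Mehler's formula, for $0<|t|\le1$ the kernel of $e^{-it\mathcal N}$ is $(2\pi|\sin t|)^{-d/2}e^{-iX\cdot X'/\sin t}$, times unimodular functions of $X$ and of $X'$. With $x_\nu$ and $x'_{\nu'}$ fixed, the phase $X\cdot X'$ pairs the remaining variables through a matrix whose determinant has modulus $|\nu\cdot\nu'|^3$. Plancherel's theorem gives
$$\|e^{-it\mathcal N}\|_{L^1_{\nu'}\to L^\infty_\nu}\le C|t|^{-3/2}.$$

The abstract theorem of Keel and Tao [12, Theorem 10.1] turns an energy bound and $|t|^{-3/2}$ decay into homogeneous and retarded $L^2_t$ estimates in $(B_0,B_1)_{2/3,2}$ and its dual. Apply it with $B_0=L^2\oplus L^2$ and $B_1=L^1_\nu\oplus L^1_{\nu'}$, and use $L^{6/5}\subset L^{6/5,2}$. For $T\le1$ this gives
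$$\|\psi\|_{L^2(0,T;L^6_\nu)}\le C\|\psi(0)\|+C\|(i\partial_t-\mathcal N)\psi\|_{L^2(0,T;L^{6/5}_{\nu'})}. \tag{A.1}$$
Taking $\psi=e^{-itm}\Pi_mf$ proves the projection bound.

Next let $y=(\mathcal N-z)^{-1}f$ and $T=(1+|\operatorname{Im}z|)^{-1}$. The dual of the projection bound gives
$$\|y\|^2\le C\sum_m|m-z|^{-2}\|f\|^2_{L^{6/5}_{\nu'}}\le CT\|f\|^2_{L^{6/5}_{\nu'}} .$$
Inserting $\psi=e^{-itz}y$ in (A.1) proves the resolvent bound.

For $\nu\cdot\nu'=0$ we use the commutation argument of Iorio and O'Carroll [9]. By taking adjoints we may assume $\operatorname{Im}z\ge0$. Then
$$(\mathcal N-z)^{-1}=\frac{i}{1+e^{-2\pi\operatorname{Im}z}}\int_0^{2\pi}e^{-it(\mathcal N-z)}\,dt .$$
Factor $g\in L^{6/5}_\nu$ as $g=Y(x_\nu)g_0$, with $Y\geq0$, $\|Y\|_3=1$ and $\|g_0\|=\|g\|_{L^{6/5}_\nu}$. Factor $f=Y'(x_{\nu'})f_0$ in the same way. Write $\mathcal N=\mathcal N'+\mathcal N''$, where $\mathcal N'$ acts on $x_{\nu'}$ and $\mathcal N''$ on the other variables. Then
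$$|\langle g,e^{-it\mathcal N}f\rangle|=|\langle Y'e^{it\mathcal N'}g_0,Ye^{-it\mathcal N''}f_0\rangle|\le\|Y'e^{it\mathcal N}g_0\|\,\|Ye^{-it\mathcal N}f_0\| .$$
By Hölder's inequality and (A.1), the integral over $[0,2\pi]$ is at most $C\|g_0\|\|f_0\|$. ∎

For functions of $(s,X)\in(0,\infty)\times\mathbb R^d$, let $\|\cdot\|_{p,\nu}$ be the $L^p$ norm in $x_\nu$ of the $L^2$ norm in all other variables, including $s$. Let $\|\cdot\|_{L^2}$ be the norm in $L^2(ds\,dX)$. As before, $\|\cdot\|$ is the norm in $X$ at fixed $s$. The next lemma is a many-body version of the estimate in [4].

**Lemma A.2 (A Carleman estimate for the heat operator).** *Let $\tau\in\mathcal T$, $\xi\in\mathbb R^d$ and $\alpha\ge2|\xi|^2$, and put*
$$\Omega=s^{-\tau/2}\exp\Big(-\frac{|X|^2}{8s}+\xi\cdot X+\alpha s\Big).$$
*Let $U\in C_c^\infty((0,\infty)\times\mathbb R^d,\mathcal K)$ with $KU\in L^2$. Suppose that $|(\partial_s+\Delta-K)U|\le F_1+F_2+\sum_\nu F_\nu$ with nonnegative functions on the right. Then, with $C_*$ depending only on $N$,*
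$$\begin{aligned}&\sup_s\|\Omega U\|+\|s^{-1/2}\Omega U\|_{L^2}+\sum_\nu\|\Omega U\|_{6,\nu}\\&\qquad\le C_*\Big(\int\|\Omega F_1\|\,ds+\|s^{1/2}\Omega F_2\|_{L^2}+\sum_\nu\|\Omega F_\nu\|_{6/5,\nu}\Big).\end{aligned}$$

*Proof.* Split $(\partial_s+\Delta-K)U$ into pieces dominated by the individual functions on the right.

**Step 1: Scalar $U$, with $K=0$, $\xi=0$ and $\alpha=0$.** We prove the estimate with $L^2(ds;L^p_\nu)$ in place of $\|\cdot\|_{p,\nu}$. Put $s=e^{-\sigma}$, $X=2\sqrt s\,Z$ and $y=s^{d/4}\Omega U$. With $\mathcal N$ acting in $Z$,
$$(\partial_\sigma+D)y=-s^{1+d/4}\Omega(\partial_s+\Delta)U,\qquad D=\tfrac12(\mathcal N-\beta),\qquad\beta=\tau-\tfrac d2\in\tfrac12+\mathbb Z .$$
In these variables, the claim is that $(\partial_\sigma+D)^{-1}$ maps each of $L^1_\sigma L^2$, $L^2_\sigma L^2$, $L^2_\sigma L^{6/5}_{\nu'}$ into each of $L^\infty_\sigma L^2$, $L^2_\sigma L^2$, $L^2_\sigma L^6_\nu$, uniformly in $\beta$.

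This inverse is convolution with $\mathcal G(\sigma)=\operatorname{sgn}(\sigma)\mathbb 1_{\{\sigma D>0\}}e^{-\sigma D}$, whose norm on $L^2$ is at most $e^{-|\sigma|/4}$. By Lemma A.1,
$$\|\mathcal G(\sigma)f\|_{L^6_\nu}\le C\sum_me^{-|\sigma||m-\beta|/2}\|\Pi_mf\| .$$
By the Cauchy–Schwarz inequality, the right side is at most $C|\sigma|^{-1/2}e^{-|\sigma|/8}\|f\|$. By Hilbert's double series inequality, its norm in $L^2(d\sigma)$ is at most $C\|f\|$. These bounds and their duals give every mapping property except $L^2_\sigma L^{6/5}_{\nu'}\to L^2_\sigma L^6_\nu$.

For that one, consider the Fourier multiplier $\mathfrak m(t)=(D+it)^{-1}$ from $L^{6/5}_{\nu'}$ to $L^6_\nu$. Lemma A.1 gives
$$\|\mathfrak m(t)\|\le C,\qquad\|t\,\mathfrak m'(t)\|\le C|t|\sum_m\big((m-\beta)^2+t^2\big)^{-1}\le C .$$
Weis's theorem [17, Theorem 3.4] states that a multiplier between UMD spaces is bounded on $L^2(\mathbb R)$ if the families $\mathfrak m(t)$ and $t\,\mathfrak m'(t)$ are $R$-bounded. Our spaces are UMD, the first has cotype 2, and the second has type 2. Uniform boundedness therefore implies $R$-boundedness, and the claim follows.

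**Step 2: The general case.** Represent $K$ as multiplication by a function $\lambda\ge0$, and consider one scalar component of $U$. The Galilean transformation
$$U\mapsto e^{2\xi\cdot X-(4|\xi|^2+\lambda)s}\,U(s,X-4s\xi)$$
turns $\partial_s+\Delta-\lambda$ into $\partial_s+\Delta$. The norms of Step 1 are invariant under translations depending on $s$. Hence Step 1 gives the estimate for $\partial_s+\Delta-\lambda$ with the weight $e^{-\kappa s}\Omega$, where $\kappa=\alpha-2|\xi|^2+\lambda\ge0$.

Since $\tau-j\in\mathcal T$, the estimate holds with the same constant for the weights
$$\Omega_j=\Big(e^{-2\kappa s}\frac{(2\kappa s)^j}{j!}\Big)^{1/2}\Omega,\qquad j\in\mathbb N_0 .$$
These satisfy $\sum_j\Omega_j^2=\Omega^2$. Take the $L^2$ norm over $j$ and the spectral variable. The outer exponents are at least 2 on the left and at most 2 on the right. Minkowski's inequality therefore moves these variables inside all the norms, and also moves $s$ inside the $L^p_\nu$ norms. ∎

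The next lemma is a probabilistic variant of Wolff's lemma [19].

**Lemma A.3 (A Hölder inequality for most exponential weights).** *Let $1\le p<q\le\infty$, $1/r=1/p-1/q$ and $\delta>0$. Let $B\subset\mathbb R^m$ be a ball. Let $Y\in L^{2r}(\mathbb R^m)$ and $\varphi$ be nonnegative, with $\varphi$ bounded and compactly supported. Then*
$$\|e^{\xi\cdot x}Y\varphi\|_p\le C|B|^{-1/(2r)}\|Y\|_{2r}\|e^{\xi\cdot x}\varphi\|_q$$
*for all $\xi\in B$ outside a set of measure at most $\delta|B|$. The constant depends only on $m,p,q,\delta$.*

*Proof.* Assume $Y\varphi\ne0$. Rename $p\xi$ as $\xi$ and $pB$ as $B$, and take $B$ closed. Let
$$F(\xi)=\log\int e^{\xi\cdot x}(Y\varphi)^p\,dx,\qquad J=(\det F'')^{1/2}.$$
Choose $\xi$ uniformly in $B$, and then choose $x$ with density $e^{\xi\cdot x-F(\xi)}(Y\varphi)^p$. Given $\xi$, the point $x$ has mean $F'(\xi)$ and covariance $F''(\xi)>0$. Given $x$, the density of $\xi$ on $B$ is $p_x(\xi)=c(x)e^{\xi\cdot x-F(\xi)}$.

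*Claim.* For every $x$, the conditional probability that $J(\xi)>Tp_x(\xi)$ tends to zero as $T\to\infty$, at a rate depending only on $m$.

To see this, put $\psi=-\log p_x$, so that $\psi''=F''$. Let $\psi_0=\min_B\psi$ and $\Sigma_t=\{\xi\in B:\psi\le\psi_0+t\}$. Convexity gives $|\Sigma_t|\le t^m|\Sigma_1|$ for $t\ge1$, and normalization gives $e^{-\psi_0}|\Sigma_1|\le e$. Hence the complement of $\Sigma_t$ has probability at most $e\int_t^\infty y^me^{-y}\,dy$.

By John's lemma, a volume-preserving affine change of variables arranges $B_\varrho\subset\Sigma_t\subset B_{m\varrho}$ for some $\varrho>0$. Let $\Sigma'=(1-\epsilon)\Sigma_t$. Then $\Sigma_t\setminus\Sigma'$ has probability at most $em\epsilon t^m$. On $\Sigma'$, convexity gives $|\nabla\psi|\le t/(\epsilon\varrho)$. Since $\nabla\psi$ is injective,
$$\int_{\Sigma'}J\le|\Sigma'|^{1/2}|\nabla\psi(\Sigma')|^{1/2}\le C(t/\epsilon)^{m/2}.$$
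Thus $\Sigma'\cap\{J>Tp_x\}$ has probability at most $C(t/\epsilon)^{m/2}/T$. Choosing $t$, then $\epsilon$, then $T$ proves the claim.

Now put
$$E_\xi=\big\{x:\ |F''(\xi)^{-1/2}(x-F'(\xi))|\le T,\ \ J(\xi)\le Tp_x(\xi)\big\}.$$
By Chebyshev's inequality and the claim, we can fix $T=T(m,\delta)$ so that $x\notin E_\xi$ has probability at most $\delta/4$. For $\xi$ outside a set of probability $\delta/2$, the set $E_\xi$ therefore carries at least half of $\int e^{\xi\cdot x}(Y\varphi)^p\,dx$.

Moreover $|E_\xi|\le CJ(\xi)$, so
$$\Big(\int_{E_\xi}Y^r\Big)^2\le|E_\xi|\int_{E_\xi}Y^{2r}\le C\int Y^{2r}(x)\,p_x(\xi)\,dx .$$
The integral of the right side over $\xi\in B$ is $C\|Y\|_{2r}^{2r}$. Outside a further set of probability $\delta/2$, we get $\|Y\|_{L^r(E_\xi)}\le C|B|^{-1/(2r)}\|Y\|_{2r}$. Hölder's inequality on $E_\xi$ finishes the proof. ∎

*Proof of Proposition 4.5.* Constants $C$ depend only on $N$ and $\ell$. We choose, in this order, a small $\delta$, a large $\Lambda$, a small $\eta_0\le\eta_*$ and a large $\tau_0$. Consider parameters $\xi=(\xi_1,\dots,\xi_N)$ and $\alpha$ with
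$$|\xi_n|\le\Lambda\eta\tau,\qquad\Lambda\eta\tau^2\le\alpha\le2\Lambda\eta\tau^2 . \tag{A.2}$$
We require $2N\Lambda\eta_0\le1$, so that $\alpha\ge2|\xi|^2$.

Let $0\le\theta(s)\le1$ be smooth, equal to one on $[1/(16\ell^2\tau),\ell^2/\tau]$, and supported in $I=[1/(32\ell^2\tau),2\ell^2/\tau]$, with $|s\theta'|\le C$. Put $\Xi=\theta\Omega$. On $I\times B_{2\ell}$,
$$|\nabla_X\log\Omega|\le C\tau,\qquad|\xi\cdot X+\alpha s|\le C\Lambda\eta\tau . \tag{A.3}$$

Let $u_1=\phi*u$, where $\phi\ge0$ is a standard mollifier supported in $B_{\delta/\tau}$. By (A.3), for small $\delta$, translation by at most $\delta/\tau$ changes $\Omega$ by a factor of at most two. Set
$$G=|\nabla u|+\tau|u|,\qquad\Theta=f^\sharp/\tau+g^\sharp,\qquad\mathcal E=\tau^{-1}\sup_s\|\Xi\Theta\|+\|\Xi\Theta\|_{L^2}.$$
Let $\mathcal X<\infty$ be the left side of the estimate in Lemma A.2 for $U=\theta u_1$.

**Step 1: The mollified function controls $u$.** Lemma 4.3 with $\mu=\tau$ and $\varpi=\Xi$, cut off away from $\operatorname{supp}u$, gives $\|\Xi G\|\le C\tau\|\Xi u\|+C\|\Xi\Theta\|$ for each $s$. Also $\|\Xi(u-u_1)\|\le2\delta\tau^{-1}\|\Xi G\|$. For small $\delta$ it follows that
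$$\|\Xi u\|\le2\|\Xi u_1\|+\tau^{-1}\|\Xi\Theta\|,\qquad\sup_s\|\Xi G\|\le C\tau(\mathcal X+\mathcal E). \tag{A.4}$$

Fix $\nu$. Partition $\mathbb R^3$ into cubes $Q$ of side $1/\tau$, and let $Q^*$ be the concentric triple of $Q$. For a function $y$ of $X$, let $y_Q$ be the norm of $\Xi y$ in $L^2(\{x_\nu\in Q\},ds\,dX)$. The same two estimates, localized in $x_\nu$, read
$$G_Q\le C\tau u_{Q^*}+C\Theta_{Q^*},\qquad u_Q\le(u_1)_Q+2\delta\tau^{-1}G_{Q^*}.$$
Take $\ell^6$ norms over $Q$ and absorb the term containing $\delta$. On each cube, Hölder's inequality gives $\tau(u_1)_Q\le\|\Xi u_1\|_{L^6(Q;L^2)}$, and Sobolev's inequality gives $\|\Xi u\|_{L^6(Q;L^2)}\le CG_Q$. Hence
$$\|\Xi u\|_{6,\nu}\le C\|G_Q\|_{\ell^6}\le C(\mathcal X+\mathcal E). \tag{A.5}$$
These bounds hold for all parameters in (A.2). From now on $\delta$ is fixed.

**Step 2: Choice of the parameters.** We find $(\xi,\alpha)$ such that, for every $n$, with $\nu=e_n$,
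$$\|\Xi A_n(x_n)G\|_{6/5,\nu}\le C(\eta_0+\Lambda^{-1})\|G_Q\|_{\ell^6}, \tag{A.6}$$
and also
$$b\int\|\Xi G\|\,ds\le C\Lambda^{-1/2}\tau^{-1}\sup_s\|\Xi G\| . \tag{A.7}$$

The ball $|x|<1/\tau$ meets a bounded number of cubes, so it contributes at most $C\eta_0\|G_Q\|_{\ell^6}$ to (A.6). Let $A_n'$ be the restriction of $A_n$ to its complement. Fix all parameters except $\xi_n$, and define step functions on $\mathbb R^3$ by
$$Y=\tau\|A_n'\|_{L^3(Q)},\qquad\varphi=\tau^{1/2}G_Q\big|_{\xi_n=0}\qquad\text{on }Q .$$
Then $\|Y\|_3\le\eta$. Since $|\xi_n|\le\tau$, the factor $e^{\xi_n\cdot x}$ is comparable to a constant on each cube. Hölder's inequality on the cubes gives
$$\|\Xi A_n'G\|_{6/5,\nu}\le C\tau\|e^{\xi_n\cdot x}Y\varphi\|_{6/5},\qquad\|e^{\xi_n\cdot x}\varphi\|_6\le C\|G_Q\|_{\ell^6}.$$
Apply Lemma A.3 with $m=3$, $p=6/5$, $q=6$ and the ball of radius $\Lambda\eta\tau$. It proves (A.6) for all but a fraction $1/(N+2)$ of the $\xi_n$.

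Next fix $\xi$. Apply Lemma A.3 in the variable $s$, with $m=p=1$, $q=\infty$, $Y=\mathbb 1_I$ and $\varphi(s)=\|\Xi G\|\big|_{\alpha=0}$. For all but a fraction $1/(N+2)$ of the $\alpha$,
$$\int\|\Xi G\|\,ds\le C(\Lambda\eta\tau^3)^{-1/2}\sup_s\|\Xi G\| .$$
Since $b^2\le\eta\tau$, this gives (A.7). By Fubini's theorem, some $(\xi,\alpha)$ in (A.2) satisfies all $N+1$ conditions. We fix it.

**Step 3: Absorption.** We have $|Pu_1|\le\phi*|f|+|\nabla\phi|*|g|$ and $\|\nabla\phi\|_1\le C\tau$. Since $b\le\tau$, (4.2) gives
$$|f|+\tau|g|\le C\Big(V+\sum_nA_n^2\Big)|u|+C\sum_nA_nG+CbG+f^\sharp+\tau g^\sharp .$$
Apply Lemma A.2 to $U=\theta u_1$, for which $|(\partial_s+\Delta-K)U|\le\theta|Pu_1|+|\theta'||u_1|$. We distribute the terms as follows.

- The terms coming from $V_\nu|u|$, $A_n^2|u|$ and $A_nG$ go into the $F_\nu$. They are bounded by Hölder's inequality, (A.5) and (A.6).
- The term coming from $bG$ goes into $F_1$. It is bounded by (A.7) and (A.4).
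- The remaining terms go into $F_2$.

The result is
$$\begin{aligned}\mathcal X\le{}&C(\eta_0+\Lambda^{-1/2})(\mathcal X+\mathcal E)+2C_*\|s^{1/2}\Xi f^\sharp\|_{L^2}\\&+C\|s^{-1/2}\Xi g^\sharp\|_{L^2}+C\|s^{1/2}\theta'\Omega u\|_{L^2}.\end{aligned}$$
Choose $\Lambda$ and $\eta_0$ so that the first coefficient is at most $1/2$. With the first bound in (A.4), this gives
$$\|s^{-1/2}\Xi u\|_{L^2}\le8C_*\|s^{1/2}\Xi f^\sharp\|_{L^2}+C\|s^{-1/2}\Xi g^\sharp\|_{L^2}+C\mathcal E+C\|s^{1/2}\theta'\Omega u\|_{L^2}. \tag{A.8}$$

**Step 4: Integration in $s$.** Put $r=|X|$, $\Omega_0^2=s^{-\tau}e^{-r^2/(4s)}$ and $c_\tau^2=4^\tau\Gamma(\tau)$. For $j=0,1,2$ and large $\tau$,
$$\int_0^\infty s^{j-1}\Omega_0^2\,ds=4^{\tau-j}\Gamma(\tau-j)\,r^{2j-2\tau}\le c_\tau^2\,\tau^{-j}r^{2j-2\tau},$$
with equality for $j=0$. With $\varsigma=4\tau s/r^2$, Stirling's formula gives
$$\Omega_0^2\le C\tau^{1/2}c_\tau^2\,r^{-2\tau}e^{-\tau(\log\varsigma+1/\varsigma-1)} .$$
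Let $1/\ell\le r\le\ell$. Where $\theta\ne1$ we have $\varsigma\notin[\frac14,4]$, and then $\log\varsigma+1/\varsigma-1>\frac12$. In particular $\int\theta^2\Omega_0^2\,ds/s\ge\frac14c_\tau^2r^{-2\tau}$ for large $\tau$.

By (A.3), replacing $\Omega$ by $\Omega_0$ costs a factor $e^{C\Lambda\eta\tau}$. The two preceding displays also give $\mathcal E\le C\tau^{-1/2}c_\tau e^{C\Lambda\eta\tau}\|r^{-\tau}\Theta\|$. Dividing (A.8) by $c_\tau$, we obtain
$$\begin{aligned}\tfrac12\|r^{-\tau}u\|\le e^{2C\Lambda\eta\tau}\Big(&\frac{8C_*+C\tau^{-1/2}}{\tau}\|r^{2-\tau}f^\sharp\|+C\|r^{1-\tau}g^\sharp\|\\&+C\tau^{1/4}e^{-\tau/4}\|r^{-\tau}u\|\Big).\end{aligned}$$
Decrease $\eta_0$ so that $2C\Lambda\eta_0\le1/8$. For $\tau\ge\tau_0$ with $\tau_0$ large, the last term contributes at most $\frac14\|r^{-\tau}u\|$, and $C\tau^{-1/2}\le C_*$. This proves (4.3) with $C_0=36C_*$. ∎

## Appendix B. Counterexamples below the critical exponents

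The following standard construction shows that Theorem 3.1(ii) fails below the critical exponents. Let $N=1$, $e=0$ and $r=|x|$. Take a radial function $\psi$, positive and smooth for $r>0$, that equals $\exp(-\log^2r)$ near the origin and $e^{-r}$ for large $r$. It vanishes to infinite order at the origin. Near that point,
$$v:=\frac{\Delta\psi}{2\psi}=\frac{2\log^2r-\log r-1}{r^2}>0 .$$
Thus $v$ is bounded below and lies in $L^p+L^\infty$ for every $p<3/2$. With $\mathbf A=0$, the product of $\psi$ and the photon vacuum is a zero-energy eigenstate of the form sum.

For the spinless operator we can move the singularity into $\mathbf A$. On a small ball about the origin, replace $v$ by $0$ and let $\mathbf A$ be $\sqrt{2v}$ times the azimuthal unit vector. Set $\mathbf A=0$ elsewhere. Then $\operatorname{div}\mathbf A=0$ and $\mathbf A\cdot\nabla\psi=0$, so the same state is an eigenstate. The scalar potential is now bounded, and $\mathbf A\in L^q$ for every $q<3$.
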